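# Geometric control from measurable sets, with an arbitrarily small loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** On any closed Riemannian manifold, a measurable set that fills a fixed proportion of every geodesic tube of width $\lambda^{-1/2}$ carries at least a proportion $\lambda^{-\varepsilon}$ of the $L^2$ mass of every wave of frequency $\lambda$. This proves the Burq–Gérard conjecture on rough damping, in every dimension, up to an arbitrarily small loss of derivatives. It also proves the case $p=2$ of the Wang–Xu–Zhang conjecture on spherical harmonics up to a factor $\lambda^{\varepsilon}$. We show that the latter conjecture, as stated, is false for every $p\ne2$.

## 1. Introduction

Let $(X,g)$ be a smooth closed connected Riemannian manifold of dimension $d\ge2$. For continuous $a\ge0$, waves are observed and stabilized by $a$ when every geodesic of some length $L$ meets $\{a>0\}$ [RT, BLR]. Two conjectures propose an extension to measurable $a$.

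**Rough damping.** Let $\Gamma_\delta(\gamma)$ be the $\delta$-neighbourhood of a geodesic $\gamma$ of length $L$. Burq and Gérard [BG] introduced the condition
$$\liminf_{\delta\to0}\ \inf_\gamma\ \operatorname{avg}_{\Gamma_\delta(\gamma)}a>0.\tag{GGCC}$$
They proved that it is necessary for uniform stabilization by a damping $0\le a\in L^\infty$, and conjectured that it is sufficient. Sufficiency is known for polygonal dampings on $\mathbb T^2$ [BG], for certain polyhedral dampings on tori [Ro], and, by Jaye and Sethi [JS], for $a\in H^{1/2}\cap L^\infty$ on $\mathbb T^2$. For general $X$ and $a$, the best decay rate we know of is the logarithmic one of Burq and Moyano [BM2].

**Logvinenko–Sereda sets.** Ortega-Cerdà and Pridhnani [OP] asked which sets $A_\lambda$ satisfy
$$\int_{A_\lambda}|e_\lambda|^p\ge c\int_X|e_\lambda|^p\quad\text{whenever }-\Delta e_\lambda=\lambda^2e_\lambda.\tag{1.1}$$
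Wang, Xu and Zhang [WXZ] answered this on $S^d$ for $p>2d/(d-1)$. For $1\le p<2d/(d-1)$, they showed that $A_\lambda$ must fill a fixed proportion of the $C\lambda^{-1/2}$-neighbourhood of every great circle. They conjectured that this *tubular geometric control condition* is also sufficient. For general such sets, the best lower bound we know of is $e^{-C\lambda}$, from propagation of smallness [BM1].

### Results

Fix $L,r,\rho>0$. A measurable $a:X\to[0,1]$ satisfies $(T_\lambda)$ if every unit speed geodesic $\gamma$ obeys
$$\frac1L\int_0^L\operatorname{avg}_{B(\gamma(s),\,r\lambda^{-1/2})}a\;ds\ge\rho.\tag{$T_\lambda$}$$
Both conditions above imply $(T_\lambda)$ for large $\lambda$ and suitable $r,\rho$. Indeed, $|\Gamma_\delta(\gamma)|\gtrsim\delta^{d-1}$, and each point of $\Gamma_\delta(\gamma)$ lies in $B(\gamma(s),2\delta)$ for an interval of $s$ of length $\delta$.

**Theorem 1.** *Let $T>L$ and $\varepsilon>0$. There is $\lambda_0=\lambda_0(X,L,r,\rho,T,\varepsilon)$ such that the following holds for $\lambda\ge\lambda_0$. If $a$ satisfies $(T_\lambda)$ and $u$ has $\sqrt{-\Delta}$-spectrum in $[\lambda-\lambda^{1/4},\lambda+\lambda^{1/4}]$, then*
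$$\int_0^T\!\!\int_Xa\,\big|e^{it\sqrt{-\Delta}}u\big|^2\ge\lambda^{-\varepsilon}\|u\|_2^2 .$$
*In particular, $\int_Xa|e_\lambda|^2\gtrsim\lambda^{-\varepsilon}\|e_\lambda\|_2^2$.*

**Theorem 2.** *Let $0\le a\in L^\infty(X)$ satisfy (GGCC), and let $\varepsilon>0$.*

1. *For $T>L$, solutions of $(\partial_t^2-\Delta)u=0$ with data in $L^2\times H^{-1}$ satisfy*
$$\|u(0)\|_{H^{-\varepsilon}}^2+\|\partial_tu(0)\|_{H^{-1-\varepsilon}}^2\le C\int_0^T\!\!\int_Xa|u|^2 .$$
2. *For large $\lambda$, $\ \|(-\Delta-\lambda^2+i\lambda a)^{-1}\|_{L^2\to L^2}\le\lambda^{-1+\varepsilon}$.*
3. *For every $n$, the energy of solutions of $(\partial_t^2-\Delta+a\partial_t)u=0$ satisfies*
$$E(t)\le C_{n,\varepsilon}(1+t)^{-n}\|(u,\partial_tu)(0)\|^2_{H^{1+\varepsilon}\times H^{\varepsilon}}.$$

**Theorem 3.** *Let $1\le p<\infty$, $p\ne2$. Let $B\subset S^d$ be a closed cap of radius in $(0,\pi/2)$. The fixed open set $A=S^d\setminus(B\cup-B)$ satisfies the tubular geometric control condition, but (1.1) fails for $A_\lambda=A$.*

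The Burq–Gérard conjecture amounts to Theorem 2(2) with $C\lambda^{-1}$ on the right. We do not prove this endpoint, nor (1.1) for $p=2$ without loss.

The main new ingredient is Theorem 4, a lower bound for a weighted $L^2$ norm in terms of *geometric* means of the weight over tubes. By contrast, the conjectured upper bound in terms of tube averages, the local Mizohata–Takeuchi estimate, fails by a power [C+].

We prove Theorem 4 for functions with spectrum in the *solid* paraboloid. This class obeys Jensen's inequality along every ray and is preserved by slicing. The induction on scale and dimension is inspired by the broad–narrow method of Bourgain and Guth [BoG]. No restriction, Kakeya or decoupling estimate is used.

## 2. A weighted inequality

In Sections 2 and 3, $d\ge1$. Write $z=(x,t)\in\mathbb R^d\times\mathbb R$, with dual variables $(\xi,\tau)$, and $D=-i\partial$. Let
$$\mathcal H=\{u\in L^2(\mathbb R^{d+1}):\operatorname{supp}\hat u\subset\{\tau\ge|\xi|^2\}\}.$$
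For $k\in\mathbb R^d$ and $\sigma>0$ put $\mathbf n_k=(-2k,1)$ and
$$\ell_k=\tau-2k\cdot\xi+|k|^2=(\tau-|\xi|^2)+|\xi-k|^2,\qquad T_k^\sigma=e^{-\sigma\ell_k(D)}\ \text{ on }\mathcal H .$$
With $p_\sigma(s)=\sigma/(\pi(\sigma^2+s^2))$, define
$$P_k^\sigma\phi(z)=\int p_\sigma(s)\phi(z+s\mathbf n_k)\,ds,\qquad Q_k^\sigma=\prod_{i=1}^d\prod_\pm P^{\sigma/2d}_{k\pm\sigma^{-1/2}e_i}.$$
Thus $T_k^\sigma$ localizes to a cap of radius $\sigma^{-1/2}$, and $Q_k^\sigma$ averages over the dual tube.

**Theorem 4.** *Let $\kappa,\Lambda>0$. Let $K\ge2$, let $\Theta$ be a $\sigma^{-1/2}$-separated subset of a ball of radius $K\sigma^{-1/2}$, and let $\phi$ be real with $\|\phi\|_\infty\le\Lambda\log K$. Then for $u\in\mathcal H$,*
$$\sum_{k\in\Theta}\int|T_k^\sigma u|^2e^{Q_k^\sigma\phi}\le C_{d,\kappa,\Lambda}K^\kappa\int|u|^2e^\phi .$$

The statement is invariant under parabolic scaling. It is also invariant under the Galilean maps $u\mapsto e^{-ik_0\cdot x+i|k_0|^2t}u(x-2k_0t,t)$, which translate $k$.

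**The kernel.** We have
$$Q_k^\sigma\phi(z)=\int q(y,s)\,\phi\big(z+\sigma^{1/2}(y,0)+\sigma s\mathbf n_k\big)\,dy\,ds,$$
where the probability density $q$ is a convolution of Cauchy distributions along directions spanning $\mathbb R^{d+1}$. Hence $q$ is smooth, and
$$|\hat q(\xi,\tau)|\le e^{-c|\xi|-c|\tau|},\qquad\int_{|z|\ge\varrho}|\partial^\alpha q|\le\frac{C_\alpha}{1+\varrho}.\tag{2.1}$$
A change of variables gives the following stability property.

**(S)** If $\Psi$ is within $\alpha\le1/2$ of the identity in $C^1(B(0,\varrho))$, then $\Psi_*(q1_{B(0,\varrho)})$ differs from $q$ in $L^1$ by $O(\alpha\varrho^{d+1}+\varrho^{-1})$. If $\Psi$ preserves $s$, only its $y$-derivatives matter. In particular, an affine map with coefficients within $\alpha$ of the identity changes $q$ by $O(\alpha^c)$ in $L^1$.

**Jensen's inequality.** For $u\in\mathcal H$ and almost every $z$, the function $s\mapsto e^{is|k|^2}u(z+s\mathbf n_k)$ lies in the Hardy space of the upper half-plane. Its value at $i\sigma$ is $T_k^\sigma u(z)$. Thus $\log|T_k^\sigma u|\le P_k^\sigma\log|u|$, and convexity of the exponential gives
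$$\int|T_k^\sigma u|^2e^{P_k^\sigma\phi}\le\int P_k^\sigma(|u|^2e^\phi)=\int|u|^2e^\phi.\tag{2.2}$$
Since $\prod_{i,\pm}T^{\sigma/2d}_{k\pm\sigma^{-1/2}e_i}=e^{-1}T_k^\sigma$, it follows that for every bounded $\phi$,
$$\int|T_k^\sigma u|^2e^{Q_k^\sigma\phi}\le e^2\int|u|^2e^\phi.\tag{2.3}$$
So Theorem 4 holds with $\kappa=d$, with no restriction on $\|\phi\|_\infty$.

**Composition.** Let $\sigma'\ge2\sigma$ and $|k-p|\lesssim\sigma^{-1/2}$. Put $\tilde k=p+\frac{\sigma'}{\sigma'-\sigma}(k-p)$. Completing the square gives
$$T_k^{\sigma'}=c\,T_{\tilde k}^{\sigma'-\sigma}T_p^\sigma,\qquad c\approx1.\tag{2.4}$$
The map $k\mapsto\tilde k$ takes $\sigma'^{-1/2}$-separated sets to $(\sigma'-\sigma)^{-1/2}$-separated sets. By (S) and (2.1),
$$|Q_{\tilde k}^{\sigma'-\sigma}\phi-Q_k^{\sigma'}\phi|+|Q_k^{\sigma'}Q_p^\sigma\phi-Q_k^{\sigma'}\phi|\lesssim(\sigma/\sigma')^c\|\phi\|_\infty.\tag{2.5}$$

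The next lemma shows that there is no loss where the weight depends essentially only on time.

**Lemma 5.** *Let $b$ be large, $b^2/2\le\sigma\le b^2$, and let $\Theta\subset B(0,C)$ be $b^{-1}$-separated. Let $\phi$ be continuous with $|\phi|\le M\lesssim\log b$. Tile $\mathbb R^{d+1}$ by boxes of side $b^3$. Call a box flat if $|\phi(x,t)-\phi(x',t)|\le1$ whenever both points lie in it. Then there is $\psi$ with $|\psi|\le M$ such that*
$$\sum_{k\in\Theta}\int|T_k^\sigma u|^2e^\psi\lesssim\int|u|^2e^\phi\qquad(u\in\mathcal H),$$
*and $\operatorname{avg}_{\mathcal B}\psi\ge\operatorname{avg}_{\mathcal B}\phi-2$ for every flat box $\mathcal B$.*

*Proof.* Let $\chi$ be smooth, equal to $1$ on $[0,\infty)$ and to $0$ on $(-\infty,-1]$. Then $m(\xi,\tau)=e^{-\tau}\chi(\tau-|\xi|^2)$ is a Schwartz function. The operator $\tilde T_k$ with multiplier $m(\sigma^{1/2}(\xi-k),\sigma\ell_k)$ agrees with $T_k^\sigma$ on $\mathcal H$. By Plancherel,
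$$\sum_k\|\tilde T_kf\|_2^2\lesssim\|f\|_2^2\quad\text{for all }f\in L^2.\tag{2.6}$$
Let $\mathcal K_k$ be the modulus of its kernel, restricted to $|z|\ge b^{5/2}$. Then $\|\mathcal K_k\|_1=O(b^{-n})$ for every $n$.

Fix a flat box $\mathcal B$ with spatial centre $x_0$, and put $\phi^0(t)=\phi(x_0,t)$. Let $h$ be the bounded outer function in the upper half-plane with $|h(t)|^2=e^{\phi^0(t)}$. Then $hu\in\mathcal H$ and
$$|T_k^\sigma(hu)|^2=|h(t+i\sigma)|^2|T_k^\sigma u|^2=e^{p_\sigma*\phi^0}|T_k^\sigma u|^2 .$$
Let $\mathcal B^-$ be the part of $\mathcal B$ at distance at least $b^{5/2}$ from its boundary. On $\mathcal B^-$,
$$|T_k^\sigma(hu)|\le|\tilde T_k(1_{\mathcal B}hu)|+e^{M/2}\mathcal K_k*|u|.$$

Define $\psi=p_\sigma*\phi^0$ on each such $\mathcal B^-$, and $\psi=-M$ elsewhere. Since $|h|^2\le e^{1+\phi}$ on $\mathcal B$, (2.6) bounds the contribution of the first terms, summed over $k$ and $\mathcal B$, by $C\int|u|^2e^\phi$. The second terms, and the remaining region, contribute $O(e^{-M}\|u\|_2^2)$, which is also acceptable.

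Finally, $\sigma\le b^2$, so $\operatorname{avg}_{\mathcal B}\psi=\operatorname{avg}_{\mathcal B}\phi^0+o(1)$. Flatness gives the last assertion. ∎

## 3. Proof of Theorem 4

We induct on $d$. Suppose that the theorem holds in dimension $d$ with some exponent $0<\kappa\le d$, for all $\Lambda$. We prove it with exponent $\kappa-c_d\kappa^2$. Iterating from (2.3) then gives every positive exponent.

Let $K$ be large. Set
$$N=K^{1/10},\quad b=N^{\kappa/(2C_d)},\quad\eta=b^{-7d-14},\quad\omega=\eta^{-2},\quad J=\lceil\eta^{-3}\rceil,$$
where $C_d=(2d+3)(7d+14)+d$. Then
$$J(\omega b)^d\approx N^{\kappa/2},\qquad b^3\le\omega\le N^{1/2}.\tag{3.1}$$
By the symmetries we may assume $\sigma=(K/N)^2$ and $\Theta\subset B(0,N)$. Put
$$I=\int|u|^2e^\phi,\qquad\Theta_1=\mathbb Z^d\cap B(0,3N),\qquad\Theta_2=b^{-1}\mathbb Z^d\cap B(0,2N).$$
Assign to each point of $\Theta$ a nearest *parent* in $\Theta_2$, and to each point of $\Theta_2$ a nearest parent in $\Theta_1$.

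Tile $\mathbb R^{d+1}$ by cubes $\square$ of side $N^3$. The averaging kernels $\mu$ in Steps 1–3 below, and the kernel of $\nabla_xQ^1_p$, have bounded mass and satisfy $|\mu|(\{|z|>s\})\lesssim N^2/s$. Therefore
$$\int\min(1,|z|/N^3)\,d|\mu|\lesssim N^{-1}\log N.\tag{3.2}$$
In particular, these averages change the cube averages of a function of size $O(\log K)$ by $o(1)$.

**Claim.** *There are functions $\psi_k=O(\log K)$, $k\in\Theta_2$, such that*
$$\sum_{k\in\Theta_2}\int|T_k^{b^2}u|^2e^{\psi_k}\lesssim N^\kappa I,\qquad\operatorname{avg}_\square\psi_k\ge\operatorname{avg}_\square\phi-3\ \text{ for every }\square.\tag{3.3}$$

A direct use of the hypothesis would cost $(Nb)^\kappa$. The Claim saves $b^\kappa$.

**Step 1: nonresonant directions.** Put $\phi_p=Q_p^1\phi$. By hypothesis,
$$\sum_{p\in\Theta_1}\int|T_p^1u|^2e^{\phi_p}\lesssim N^\kappa I .$$
Apply Lemma 5 to $T_p^1u$ and $\phi_p$ in the Galilean frame of $p$, and use (2.4). We obtain weights $\psi^p$ with
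$$\sum_{p\in\Theta_1}\ \sum_{k\text{ with parent }p}\int|T_k^{b^2}u|^2e^{\psi^p}\lesssim N^\kappa I.\tag{3.4}$$

Call $p$ *resonant* for $\square$ if $\operatorname{avg}_\square|\nabla_x\phi_p|^2>\eta$. In the frame of $p$, the second derivatives of $\phi_p$ are $O(\log K)$. A nonflat box has a point where $|\nabla_x\phi_p|\gtrsim b^{-3}$, and this bound persists within distance $b^{-4}$. So the average of $|\nabla_x\phi_p|^2$ over a nonflat box is $\gtrsim b^{-6-7(d+1)}=b\eta$.

If $p$ is not resonant for $\square$, the nonflat boxes inside $\square$ thus occupy a fraction $O(1/b)$ of it. The boxes have diameter $O(Nb^3)$, so those meeting $\partial\square$ occupy a fraction $O(1/N)$. Hence
$$\operatorname{avg}_\square\psi^p\ge\operatorname{avg}_\square\phi_p-2-o(1)\ge\operatorname{avg}_\square\phi-3.\tag{3.5}$$

**Step 2: resonant directions lie near few hyperplanes.** Fix $\square$ and put $f=\phi1_\square$. By (3.2),
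$$\operatorname{avg}_\square|\nabla_xQ_p^1(\phi-f)|^2\lesssim N^{-1}\log^3K=o(\eta).$$
If $f=0$, no $p$ is resonant. Otherwise let $\nu$ be the probability measure proportional to $|\hat f|^2$. For resonant $p$, Plancherel and (2.1) give
$$\int|\xi|^2e^{-c|\xi|-c|\tau-2p\cdot\xi|}\,d\nu\gtrsim\eta/\log^2K.$$
The integrand is bounded, and it is $O(\eta^2)$ outside the set
$$\{|\xi|\ge\eta,\ |\tau-2p\cdot\xi|\le\eta^{-1}\}.$$
This set therefore has $\nu$-measure at least $\eta^2$. For $(\xi,\tau)$ in it, $p$ lies within $\omega/2$ of the hyperplane $\{k:2k\cdot\xi=\tau\}$.

Draw $J$ independent samples from $\nu$. They all miss the set attached to a given resonant $p$ with probability at most $e^{-1/\eta}=o(N^{-d})$. So some $J$ hyperplanes pass within $\omega/2$ of all resonant $p$.

Fix a family $\mathcal P$ of $O(N^d)$ hyperplanes that approximates every hyperplane to within distance $1$ in $B(0,4N)$. We obtain $\mathcal P_\square\subset\mathcal P$ with $|\mathcal P_\square|\le J$, such that each $k\in\Theta_2$ with resonant parent lies within $\omega$ of a member of $\mathcal P_\square$.

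**Step 3: slicing.** For $\Pi\in\mathcal P$, let $\phi_\Pi=\phi$ on the cubes with $\Pi\in\mathcal P_\square$, and $\phi_\Pi=\phi-\log|\mathcal P|$ elsewhere. Then
$$\sum_\Pi e^{\phi_\Pi}\le(J+1)e^\phi .$$
Let $\Theta_\Pi$ be a maximal $\omega$-separated subset of $\Pi\cap B(0,3N)$.

After a rotation and a Galilean map, $\Pi=\{k_d=0\}$. Almost every slice $u|_{x_d=\mathrm{const}}$ lies in the space $\mathcal H$ of dimension $d-1$, because $\tau\ge|\xi|^2\ge|\xi'|^2$. For $o\in\Pi$, the operator $T_o^{\omega^{-2}}$ acts on each slice separately. The theorem in dimension $d-1$, or (2.2) when $d=1$, gives
$$\sum_{o\in\Theta_\Pi}\int|T_o^{\omega^{-2}}u|^2e^{Q'_o\phi_\Pi}\lesssim N^{\kappa/2}\int|u|^2e^{\phi_\Pi},$$
where $Q'_o$ is the corresponding average within slices.

If $k\in\Theta_2$ is within $\omega$ of $\Pi$, choose $o\in\Theta_\Pi$ within $2\omega$ of $k$. With $\tilde k$ as in (2.4), set
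$$\psi_{k,\Pi}=P_{\tilde k}^{b^2-\omega^{-2}}Q_o'\phi_\Pi .$$
Each $o$ is chosen $O((\omega b)^d)$ times. By (2.2), (2.4) and (3.1),
$$\sum_\Pi\sum_k\int|T_k^{b^2}u|^2e^{\psi_{k,\Pi}}\lesssim J(\omega b)^dN^{\kappa/2}I\lesssim N^\kappa I.\tag{3.6}$$
By (3.2), $\operatorname{avg}_\square\psi_{k,\Pi}=\operatorname{avg}_\square\phi+o(1)$ whenever $\Pi\in\mathcal P_\square$.

Now define $\psi_k$ cube by cube. If the parent $p$ of $k$ is not resonant for $\square$, take $\psi^p$. Otherwise take $\psi_{k,\Pi}$ for some $\Pi\in\mathcal P_\square$ within $\omega$ of $k$. The Claim follows from (3.4)–(3.6).

**Step 4: conclusion.** For each $k\in\Theta_2$, apply the hypothesis to $T_k^{b^2}u$, the weight $\psi_k$, and the children $k'\in\Theta$ of $k$. By (2.4), (2.5) and (3.3),
$$\sum_k\sum_{k'}\int|T_{k'}^\sigma u|^2e^{Q_{k'}^\sigma\psi_k}\lesssim\Big(\frac K{Nb}\Big)^\kappa N^\kappa I=K^\kappa b^{-\kappa}I .$$
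The gradient of the kernel of $Q_{k'}^\sigma$ has $L^1$ norm $O(N\sigma^{-1/2})=O(N^{-8})$. So every translate of this kernel is within $O(N^{-5})$ in $L^1$ of a probability density that is constant on each cube. By (3.3), $Q_{k'}^\sigma\psi_k\ge Q_{k'}^\sigma\phi-4$ everywhere.

Since $b^\kappa=K^{\kappa^2/(20C_d)}$, this is the required improvement. ∎

## 4. Proof of Theorem 1

We apply Theorem 4 repeatedly in coordinates that move along geodesics.

### 4.1. Setup

We may assume $\varepsilon<1/100$. Suppose the theorem fails for a large $\lambda$ and some $u$ with $\|u\|_2=1$. Put
$$R=\lambda^{1/2},\qquad M=\varepsilon\log\lambda,\qquad\phi=M1_{\{a\ge\rho/2\}}.$$
Replace $g$ by $\lambda g$, keeping the measure, and let $U(t)=e^{-it\Delta}u$ for the new Laplacian. The frequencies $\mu$ of $u$ satisfy $\mu^2/\lambda=2\mu-\lambda+O(\lambda^{-1/2})$. Hence
$$\int_0^{T/2}\!\!\int_X|U|^2e^\phi\lesssim1,\qquad\|\nabla U(t)\|_2\lesssim R,\qquad\|(\Delta+R^2)U(t)\|_2\lesssim R^{1/2}.\tag{4.1}$$

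Let $\pi:\mathcal F\to X$ be the orthonormal frame bundle, with its natural measure projecting to that of $X$. For $y\in\mathbb R^d$, let $\theta_y$ transport a frame for unit time along the geodesic whose velocity has coordinates $y$ in that frame. Each $\theta_y$ preserves the measure.

For $\zeta=(F,k,t_0)\in\mathcal F\times\mathbb R^d\times\mathbb R$, define
$$\chi_\zeta(y,t)=\pi\theta_y\theta_{-2tk}F,\qquad\phi_\zeta=\phi\circ\chi_\zeta,$$
$$v_\zeta(y,t)=e^{-ik\cdot y+i|k|^2t}\,U(\chi_\zeta(y,t),t_0+t),$$
$$\zeta+(y,t,\eta)=(\theta_y\theta_{-2tk}F,\ k+\eta,\ t_0+t).$$
For fixed $(y,t,\eta)$, this shift preserves $d\mu_\sigma=\sigma^{d/2}dF\,dk\,dt_0$.

Let $G_\eta^s=e^{-s|D_y-\eta|^2}$, and put
$$W_s(\zeta)=|G_0^sv_\zeta(0,0)|,\qquad\Phi_s(\zeta)=Q_0^s\phi_\zeta(0,0),\qquad I(\sigma)=\int_{Z_\sigma}W_\sigma^2e^{\Phi_\sigma}\,d\mu_\sigma,$$
where
$$Z_\sigma=\{|k|\le2R+10\sigma^{-1/2},\ \ \sigma^{1/2}\le t_0\le T/2-\sigma^{1/2}\}.$$
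Working in *$\sigma$-units* means measuring $y,t,\eta$ in units of $\sigma^{1/2},\sigma,\sigma^{-1/2}$.

Plancherel in $k$ gives, for every $t_0$ and $f\in L^2(\mathbb R^d)$,
$$\iint|\langle v_\zeta(\sigma^{1/2}\cdot,0),f\rangle|^2\,\sigma^{d/2}dF\,dk=(2\pi)^d\|f\|_2^2.\tag{4.2}$$
We measure errors by
$$m_\sigma(\zeta)=\|(1+|y|^2+|D|^2)^{-d}v_\zeta(\sigma^{1/2}\cdot,0)\|_2 .$$
The operator here is Hilbert–Schmidt, so (4.2) gives
$$\iint m_\sigma^2\,\sigma^{d/2}dF\,dk\lesssim1.\tag{4.3}$$
In $\sigma$-units, $|\langle v_\zeta(\cdot,t),f\rangle|$ is at most $m_\sigma(\zeta+(0,t,0))$ times a fixed Schwartz seminorm of $f$. Below, powers written $(\cdot)^C$ have exponents depending only on $d$.

**Lemma 6.** *Let $R^{-3}\le\sigma\le1$ and $|k|\le2R+10\sigma^{-1/2}$. Write $\zeta'=\zeta+(y,t,\eta)$.*

**(a)** *In $\sigma$-units, on $|y|\le R^{1/2}$,*
$$(D_t-|D_y|^2-V(t,y))v_\zeta=\mathcal Ev_\zeta .$$
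*Here $V(t,\cdot)$ is a real quadratic form with coefficients $O(\sigma^{5/3})$. The operator $\mathcal E$ is of second order in $y$, and its coefficients and their $y$-derivatives are $O(R^{-1}\langle y\rangle^3)$.*

**(b)** *In $\sigma$-units, if $s\ge1$ and $|y|,|\eta|,s\le B\le R^{1/100}$, then*
$$\big|W_{s\sigma}(\zeta')-|G_\eta^sv_\zeta(y,t)|\big|\lesssim B^CR^{-1}\big(m_\sigma(\zeta+(0,t,0))+m_\sigma(\zeta')\big).$$

**(c)** *Without passing to $\sigma$-units, if $\sigma\le s\le\sigma^{0.99}$, $|y|\le r$ and $|\eta|\le4\sigma^{-1/2}$, then*
$$|\Phi_s(\zeta')-Q_\eta^s\phi_\zeta(y,t)|\lesssim M\sigma^c .$$

*Proof.* (a) In the normal coordinates $y$,
$$\Delta=\Delta_y+A_1(y/R)\partial_y^2+R^{-1}A_2(y/R)\partial_y,\qquad\partial_t\chi_\zeta=-2k+A_3(y/R)k .$$
The $A_i$ are real and uniformly smooth. Moreover $A_2$ vanishes at $0$, and $A_1,A_3$ vanish there to second order. For $A_3$ this follows from the Jacobi equation, since the frame is parallel.

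Conjugating $(D_t+\Delta)U=0$ by the phase replaces $D_y$ by $D_y+k$, and the flat terms become $D_t-|D_y|^2$. Let $V$ be the quadratic Taylor part of the remaining terms that are quadratic in $k$. In $\sigma$-units its size is
$$\sigma^2|k|^2R^{-2}\lesssim\sigma^2+\sigma R^{-2}\lesssim\sigma^{5/3}.$$
All other terms obey the bound for $\mathcal E$, because $\sigma^{1/2}|k|\lesssim R$.

(b) Cut off the Gaussian defining $W_{s\sigma}(\zeta')$ at $|y'|\approx R^{1/10}$. The tail is $O(R^{-n})$ in every Schwartz seminorm. The change between the two normal charts, whose frames are parallel, has no quadratic term. In $\sigma$-units it is
$$y'\mapsto y+y'+O\big(\sigma R^{-2}(1+|y|+|y'|)^3\big),$$
with the same bound on derivatives of the error. In these units $|k|\lesssim R$, so the phase error is $O(R^{-1}(1+|y|+|y'|)^3)$. Up to a unimodular constant, the two test functions therefore differ by $O(B^CR^{-1})$ in the required seminorm.

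(c) Use the original metric for a moment. For small vectors $\alpha_1,\dots,\alpha_4$, define $Y$ by
$$\pi\theta_{\alpha_4}\theta_{\alpha_1+\alpha_3}\theta_{\alpha_2}F=\pi\theta_Y\theta_{\alpha_1}F .$$
The smooth function $Y-\alpha_2-\alpha_3-\alpha_4$ has zero differential at the origin. It vanishes when only $\alpha_1$, or only $\alpha_2$, is nonzero. Hence it is
$$O\big((|\alpha_1|+|\alpha_3|+|\alpha_4|)(|\alpha_2|+|\alpha_3|+|\alpha_4|)\big),$$
and its $\alpha_4$-derivative is $O(\sum|\alpha_i|)$.

Truncate $q$ to a ball of radius $\sigma^{-c_0}$, with $c_0$ small. The average $\Phi_s(\zeta')$ then involves only points $\chi_{\zeta'}(y',t')$ with $|y'|\le\sigma^{0.49}$ and $|t'|\le\sigma^{0.98}$. Take $(\alpha_i)=R^{-1}(-2t'k,\,y,\,-2t'\eta,\,y')$ and use $R^{-1}\le\sigma^{1/3}$. In the rescaled metric this gives
$$\chi_{\zeta'}(y',t')=\chi_\zeta\big(y+y'-2t'\eta+O(\sigma^{0.8}),\ t+t'\big),$$
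where the error has $y'$-derivative $O(\sigma^{1/3})$. Apply (S) with $\alpha=O(\sigma^{0.3})$. ∎

We also use the standard calculus of Gaussian wave packets [Ha]. The propagator $\mathcal U(t)$ of $D_t=|D_y|^2+V$ is unitary and maps Gaussians to Gaussians. Their phase-space centres and complex widths are transformed by the classical linear flow.

By Lemma 6(a) and Duhamel's formula, with a cutoff at $|y|\approx R^{1/2}$, we have in $\sigma$-units
$$|\langle v_\zeta(t),\mathcal U(t)f\rangle-\langle v_\zeta(0),f\rangle|\lesssim B^CR^{-1}\int_{|t'|\le|t|}m_\sigma(\zeta+(0,t',0))\,dt'.\tag{4.4}$$
This holds whenever the Gaussians $\mathcal U(t')f$ have norms, centres, widths and inverse widths bounded by $B\le R^{1/100}$.

### 4.2. One step in scale

**Lemma 7.** *Fix $\kappa,\Lambda>0$ and a sufficiently small $\delta>0$. Let $\sigma\ge R^{-3}$, $K=\sigma^{-\delta}$ and $K^2\sigma\le M^{-3/4}$. Then, for some $c=c(\delta)>0$,*
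$$I(K^2\sigma)\lesssim\mathcal D\,e^{M\sigma^c}\big(I(\sigma)+(KM)^C\big),$$
*where $\mathcal D=K^\kappa$ if $M\le\Lambda\log K$, and $\mathcal D=K^d$ otherwise.*

*Proof.* Fix $\zeta$ with
$$|k|\le2R+5\sigma^{-1/2},\qquad2\sigma^{1/2}\le t_0\le T/2-2\sigma^{1/2}.\tag{4.5}$$
Work in $\sigma$-units and put $S=K^3$, $v=v_\zeta$. Let $\beta$ be a smooth cutoff equal to $1$ on $|y|\le MS^2$ and supported in twice that ball. Let $\mathcal U_0(t)=e^{it|D|^2}$ and $w(t)=\mathcal U_0(t)\beta v(0)$. For $f=v,w$ set
$$\mathcal J_f(s,n)=s^{d/2}\int_{|y|,|t|\le nS,\ |\eta|\le n}|G_\eta^sf|^2\,e^{Q_\eta^s\phi_\zeta}\,dy\,dt\,d\eta .$$
Write $\mathrm{Err}$ for any quantity whose $\mu_\sigma$-integral over (4.5) is $O((KM)^C)$. Call an error *negligible* if it is bounded by $(KM)^Ce^{-M}$ times an average of shifts of $m_\sigma$. All weights are at most $e^M$, so by (4.3) negligible errors contribute only to $\mathrm{Err}$.

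**Comparison of $v$ and $w$.** We claim that for $s\in\{1,K^2\}$ and $n\le3$,
$$\mathcal J_v(s,n)\lesssim e^{M\sigma^c}\mathcal J_w(s,n+1)+\mathrm{Err},\tag{4.6}$$
and that the same holds with $v$ and $w$ exchanged.

Write $G_\eta^sf(y)=\langle f,g\rangle$, with $g$ a Gaussian in $y'$. By (4.4) and Gaussian decay, up to negligible errors,
$$\langle v(t),g\rangle=\langle w(t),\mathcal U_0(t)\mathcal U(t)^{-1}g\rangle,\qquad\langle w(t),g\rangle=\langle v(t),\mathcal U(t)\mathcal U_0(t)^{-1}g\rangle .$$
For $|t|\le4S$, the two classical flows differ by $O(S^C\sigma^{5/3})$. So for small $\delta$, the conjugate of either new test function has the form
$$c_1\,\bar g\,e^{z_0\cdot x+Hx\cdot x},\qquad x=(y'-y)/\sqrt s,\qquad|c_1|\lesssim1,\qquad|z_0|+|H|\le\sigma^{8/5}.$$

For $f=v(t)$ or $w(t)$, consider the entire function $\Xi(z)=\int f\bar g\,e^{z\cdot x}dy'$. It is bounded by $(KM)^Ce^{2|z|^2}$ times a shift of $m_\sigma$, and
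$$|\Xi(z)|=e^{|\operatorname{Re}z|^2}\,\big|G^s_{\eta-\operatorname{Im}z/\sqrt s}\,f(y+2\sqrt s\operatorname{Re}z)\big|.\tag{4.7}$$
By Takagi's factorization, $2H=H_1H_1^{\mathsf T}$ with $|H_1|\lesssim\sigma^{4/5}$. For a standard real Gaussian vector $\mathcal N$,
$$\int f\bar g\,e^{z_0\cdot x+Hx\cdot x}\,dy'=\mathbb E\,\Xi(z_0+H_1\mathcal N).$$
The event $|z_0+H_1\mathcal N|>\sigma^{1/10}$ contributes a negligible error, since its Gaussian tail is $O(e^{-c\sigma^{-7/5}})$ and $\sigma^{-7/5}\ge M^{21/20}$. On the complementary event, $|\Xi|^2\lesssim\operatorname{avg}_{|z|\le2\sigma^{1/10}}|\Xi|^2$ by subharmonicity.

For such $z$, the shift in (4.7) changes $Q_\eta^s\phi_\zeta$ by $O(M\sigma^c)$, by (S). Integrating in $(y,t,\eta)$ proves (4.6) and its counterpart.

**The flat estimate.** The function $\tilde w=(1-it/S)^{-1}w$ lies in $\mathcal H$. For $|t|\le3S$ and $s\le K^2$, we have $|T_\eta^s\tilde w|\approx|G_\eta^sw|$. For $|p|\le1$, we also have $\|T_p^1\tilde w\|_2\lesssim(KM)^Cm_\sigma(\zeta)$.

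Put $\psi=1_{\{|y|,|t|\le3S\}}Q_p^1\phi_\zeta$. By (2.1) and (2.5),
$$Q_{\tilde\eta}^{K^2-1}\psi\ge Q_\eta^{K^2}\phi_\zeta-O(MK^{-c})\qquad\text{for }|y|,|t|\le2S,\ |\eta|\le2 .$$
Apply Theorem 4 to $T_p^1\tilde w$ and $\psi$, or apply (2.3) if $M>\Lambda\log K$. Use (2.4), with $\eta$ ranging over a translate of $K^{-1}\mathbb Z^d$ in $B(0,2)$. Averaging over the translates and over $p$ gives
$$\mathcal J_w(K^2,2)\lesssim\mathcal De^{M\sigma^c}\big(\mathcal J_w(1,3)+\mathrm{Err}\big).$$
Combining this with both forms of (4.6), and decreasing $c$,
$$\mathcal J_v(K^2,1)\lesssim\mathcal De^{M\sigma^c}\big(\mathcal J_v(1,4)+\mathrm{Err}\big).$$

Integrate over the region (4.5) and use Lemma 6(b),(c). Every shift of (4.5) occurring on the left contains $Z_{K^2\sigma}$. Every shift occurring on the right lies in $Z_\sigma$. Both sets of shifts have volume $\approx S^{d+1}$, and $K^d\mu_\sigma=\mu_{K^2\sigma}$. The lemma follows. ∎

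### 4.3. Iteration

**Lemma 8.** *For large $\lambda$, $\ I(M^{-3/4})\le e^{\rho M/10}$.*

*Proof.* Choose scales $\sigma_{j+1}=\sigma_j^{1-2\delta}$ with $\sigma_0\in[R^{-3},R^{-5/2}]$ and $\sigma_n=M^{-3/4}$. Then $n=O_\delta(\log M)$.

We first show that $I(\sigma_0)\lesssim1$. Write $\sigma=\sigma_0$, and fix $t_0$ and $|k|\lesssim\sigma^{-1/2}$. By convexity,
$$W_\sigma^2e^{\Phi_\sigma}\le\mathbb E\,|U(x_1,t_0)|^2e^{\phi(x_2)},$$
where $x_1=\pi\theta_{\sqrt\sigma y'}F$ and $x_2=\pi\theta_{\sqrt\sigma y}\theta_{-2\sigma sk}F$. Here $y'$ is Gaussian and $(y,s)$ has law $q$. By (4.1),
$$\|U(x_1,t_0)-U(x_2,t_0)\|_{L^2(\mathcal F)}\lesssim\min\big(1,R\sqrt\sigma(|y'|+|y|+|s|)\big).$$
The mean square of the right side is $O(R\sqrt\sigma)=O(e^{-M})$. We may therefore replace $x_1$ by $x_2$, and (4.1) gives $I(\sigma_0)\lesssim1$.

Now iterate Lemma 7. The implicit constants and the factors $e^{M\sigma_j^c}$ contribute $e^{o(M)}$ in total. The product of all the $K_j$ is at most $R^{3/2}$. The product of those with $\Lambda\log K_j<M$ is at most $e^{M/(2\Lambda\delta)}$. Also $K_j\le R^{3\delta}$. Hence
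$$\log I(\sigma_n)\le C(\kappa+\delta)\log R+\frac{dM}{2\Lambda\delta}+o(M),$$
with $C$ depending only on $d$. Since $\log R=M/(2\varepsilon)$, it suffices to take $\kappa,\delta$ small and then $\Lambda$ large. ∎

### 4.4. The contradiction

Put $\sigma=M^{-3/4}$, $\tau_0=(T-L)/10$ and
$$Z=\{\,\big||k|-R\big|\le R^{1/2},\ \ \tau_0\le t_0\le2\tau_0\}.$$
We first show that
$$\int_ZW_1^2\,d\mu_1\gtrsim1.\tag{4.8}$$
Let $m_1'$ be defined like $m_1$, with $(\Delta+R^2)U$ in place of $U$. Pair $(\Delta+R^2)U$ with the cut-off wave packet defining $W_1$, and integrate by parts. This gives
$$\big|R^2-|k|^2\big|\,W_1\lesssim m_1'+(1+|k|+|k|^2R^{-2})m_1 .$$
So $W_1\lesssim R^{-3/2}m_1'+R^{-1/2}m_1$ when $||k|-R|>R^{1/2}$. By (4.1) and (4.3), these $k$ carry mass $O(R^{-1})$. Now (4.2) gives (4.8).

We next use $(T_\lambda)$ to show that the integral in (4.8) is $o(1)$. For $\zeta\in Z$, let $t_1=LR/(2|k|)=L/2+o(1)$. The geodesic $\chi_\zeta(0,t)$, $0\le t\le t_1$, has length $L$ in the original metric. So the average of $\phi_\zeta$ over $\{|y|\le r\}\times[0,t_1]$ is at least $(\rho/2-o(1))M$.

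By (2.1) and Lemma 6(c), the same is true of $\Phi_\sigma(\zeta+(y,t,0))$. This function is at most $M$. It is therefore at least $\rho M/4$ on a subset $E_\zeta$ of the cylinder with $|E_\zeta|\gtrsim1$.

Put $h_t(y)=G_0^\sigma v_\zeta(y,t)$. Lemmas 6(b) and 8 give
$$\int_Z\int_{E_\zeta}|h_t(y)|^2\,dy\,dt\,d\mu_\sigma\lesssim e^{-\rho M/4}I(\sigma)+M^CR^{-2}\lesssim e^{-\rho M/10}.\tag{4.9}$$

For a set of times of measure $\gtrsim1$, the section $E_{\zeta,t}$ has measure $\gtrsim1$. Fix such a time and put $m=m_\sigma(\zeta+(0,t,0))$. The function $h_t$ is entire, with
$$|h_t(z)|\lesssim m\,e^{|z|^2/\sigma}\quad(z\in\mathbb C^d),\qquad|h_t(y)|\lesssim m\,\langle y/\sqrt\sigma\rangle^{2d}\quad(y\in\mathbb R^d).$$
Let $P$ be its Taylor polynomial of degree $n=\lceil M^{7/8}\rceil$, and let $r_1=M^{1/(20(d+1))}$. Cauchy's estimates at radius $M^{1/16}$ give
$$|h_t-P|\lesssim m\,(er_1M^{-1/16})^n\quad\text{on }B(0,r_1).$$

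The Remez inequality of Brudnyi and Ganzburg [BrG] states that
$$\sup_B|P|\le(4d|B|/|E|)^n\sup_E|P|$$
for real polynomials of degree $n$ and measurable subsets $E$ of a ball $B$. Apply it to the real and imaginary parts of $P$. Take $E$ to be a half of $E_{\zeta,t}$ on which $|h_t|\lesssim\|h_t\|_{L^2(E_{\zeta,t})}$. Since $r_1^{d+1}M^{-1/16}\to0$, we obtain
$$\sup_{B(0,r_1)}|h_t|\le e^{o(M)}\|h_t\|_{L^2(E_{\zeta,t})}+e^{-n}m.\tag{4.10}$$

Finally apply (4.4) at scale $1$ to the Gaussian $f$ defining $W_1(\zeta)$. The Gaussians $\mathcal U(t)f$, $0\le t\le t_1$, lie in a fixed compact family. Since $\sigma$ is small, $\mathcal U(t)f=G_0^\sigma f_t$ with $f_t$ in another such family. Thus $\langle v_\zeta(t),\mathcal U(t)f\rangle=\langle h_t,f_t\rangle$.

Use (4.10) on $B(0,r_1)$ and the Gaussian decay of $f_t$ outside it. This yields
$$W_1(\zeta)^2\lesssim e^{o(M)}\int_{E_{\zeta,t}}|h_t|^2+e^{-M^c}m^2+R^{-2}\int_{|t'|\le L}m_1(\zeta+(0,t',0))^2\,dt' .$$
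Average over the chosen times and integrate over $Z$. Since $\mu_1=M^{3d/8}\mu_\sigma$, (4.3) and (4.9) give $\int_ZW_1^2\,d\mu_1=o(1)$. This contradicts (4.8) and proves Theorem 1. ∎

## 5. Proof of Theorem 2

Theorem 1 applies to $a/\|a\|_\infty$ for all large $\lambda$. We may assume $\varepsilon<1$.

**(1)** Write $\|u\|_{(s)}$ for the $H^s\times H^{s-1}$ norm of the data. Choose $T'\in(L,T)$ and a nonzero $\chi\in C_c^\infty(0,T-T')$. For real $\lambda$ put
$$u_\lambda(t)=\int\chi(t')e^{-i\lambda t'}u(t+t')\,dt' .$$
This multiplies the mode of time frequency $\pm\mu$ by $\hat\chi(\lambda\mp\mu)$. The modes with $|\lambda\mp\mu|>|\lambda|^{1/4}$ contribute $O(|\lambda|^{-n}\|u\|_{(-2)})$ for every $n$. Apply Theorem 1, or its complex conjugate, to the other modes. Multiplying by $|\lambda|^{2s}$ and integrating, we get for $s\ge0$
$$\|u\|_{(s-\varepsilon)}^2\lesssim\int|\lambda|^{2s}\int_0^{T'}\!\!\int_Xa|u_\lambda|^2\,d\lambda+\|u\|_{(-2)}^2.\tag{5.1}$$
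For $s=0$, Plancherel bounds the first term by $C\int_0^T\!\int_Xa|u|^2$.

Suppose the last term could not be removed. Compactness would then give a nonzero element of the space $\mathcal V$ of solutions with $\|u\|_{(-2)}<\infty$ and $a\int\psi(t)u(t)\,dt=0$ for all $\psi\in C_c^\infty(0,T)$.

By (5.1), all the norms $\|\cdot\|_{(s)}$, $s\ge-2$, are equivalent on $\mathcal V$. So $\mathcal V$ is finite-dimensional and invariant under $\partial_t$. It therefore contains some $e^{zt}e(x)$, where $e$ is an eigenfunction with $ae=0$. This is impossible, because nodal sets have measure zero.

**(2)** Let $u'$ be the projection of $u$ to the spectral window of Theorem 1. Both $\|u-u'\|_2$ and $\|(\sqrt{-\Delta}-\lambda)u'\|_2$ are at most $\lambda^{-1}\|(\Delta+\lambda^2)u\|_2$. Theorem 1 therefore gives
$$\|u\|_2\lesssim\lambda^{\varepsilon/3}\big(\|a^{1/2}u\|_2+\lambda^{-1}\|(\Delta+\lambda^2)u\|_2\big).$$
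If $f=(-\Delta-\lambda^2+i\lambda a)u$, then
$$\lambda\|a^{1/2}u\|_2^2\le\|f\|_2\|u\|_2,\qquad\|(\Delta+\lambda^2)u\|_2\lesssim\|f\|_2+\lambda\|a^{1/2}u\|_2 .$$
Hence $\|u\|_2\lesssim\lambda^{-1+2\varepsilon/3}\|f\|_2$.

**(3)** We use the Borichev–Tomilov theorem [BT], in the form of [AL, Proposition 2.4]. If $a$ annihilates no eigenfunction and the resolvent in (2) is $O(\lambda^{-1+1/\alpha})$, then
$$E(t)^{1/2}\lesssim t^{-\alpha}\|(u,\partial_tu)(0)\|_{H^2\times H^1}.$$
By (2), this holds for every $\alpha>0$. Interpolating with $E(t)\le E(0)$ gives (3). ∎

## 6. Proof of Theorem 3

We follow the idea of Fefferman's counterexample for the ball multiplier [Fe], using a Besicovitch configuration in the style of Keich [Ke].

Every great circle meets the equator orthogonal to the centre of $B$, and $A$ contains a fixed neighbourhood of that equator. So $A$ satisfies the tubular condition.

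Write points of $S^d$ as $x=(\sqrt{1-|x'|^2}\,e_\theta,x')$, where $e_\theta=(\cos\theta,\sin\theta)$ and $x'\in\mathbb R^{d-1}$. Place the centre of $B$ on the circle $x'=0$. The part of this circle in $A$ corresponds to an arc $I\subset\mathbb R/\pi\mathbb Z$ with two distinct endpoints.

For $\omega\in\mathbb R^2$, let $e,e'$ be an orthonormal basis of the plane
$$\{(y,\ell^{-1/2}\omega\cdot y,0):y\in\mathbb R^2\}\subset\mathbb R^{d+1}.$$
Then $Y_\omega=(x\cdot e+ix\cdot e')^\ell$ is a spherical harmonic of degree $\ell$. With $x'=\ell^{-1/2}(s,s')$,
$$|Y_\omega|^2\longrightarrow\exp\big(-(s-\omega\cdot e_\theta)^2-|s'|^2\big)\qquad(\ell\to\infty),$$
with Gaussian domination.

Suppose (1.1) holds. Apply it to $\sum_{\omega\in\Omega}\pm Y_\omega$ for a finite set $\Omega$, use Khintchine's inequality, and let $\ell\to\infty$. With $q=p/2$, we get
$$\int_0^\pi\mathcal S(\theta)\,d\theta\le C\int_I\mathcal S(\theta)\,d\theta,\qquad\mathcal S(\theta)=\int_{\mathbb R}\Big(\sum_{\omega\in\Omega}e^{-(s-\omega\cdot e_\theta)^2}\Big)^qds,\tag{6.1}$$
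where $C$ is independent of $\Omega$.

Fix $H\in GL_2(\mathbb R)$, and let $\Omega$ consist of the $2^n$ points
$$H^{\mathsf T}\sum_{j=1}^n\epsilon_j2^{n-j}(1,-j/n),\qquad\epsilon_j\in\{0,1\}.$$
Write $He_\theta=c(\theta)(t,1)$, so that $|c(\theta)|\approx1$ for $0\le t\le3$. The Gaussians in (6.1) have centres
$$c(\theta)\sum_j\epsilon_j2^{n-j}(t-j/n).$$

If $t\in[2,3]$, each coefficient $2^{n-j}(t-j/n)$ is at least twice the next, and the last is at least $1$. The centres are then $\gtrsim1$-separated, so $\mathcal S\approx2^n$.

If $t\in[0,1/2]$, put $i=\lfloor nt\rfloor$. Fixing $\epsilon_1,\dots,\epsilon_i$ confines $2^{n-i}$ centres to an interval of length $O(2^{n-i}/n)$, and $2^{n-i}/n\to\infty$. Apply Hölder's inequality to each such group, and sum using the superadditivity or subadditivity of $x^q$. This gives
$$\mathcal S\gtrsim2^nn^{q-1}\quad\text{if }q>1,\qquad\mathcal S\lesssim2^nn^{q-1}\quad\text{if }q<1 .$$

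Projective maps act transitively on arcs with distinct endpoints. If $q>1$, choose $H$ so that $I$ corresponds to $2<t<3$. If $q<1$, choose $H$ so that $I$ corresponds to $0<t<1/2$. In both cases (6.1) forces $n^{|q-1|}\lesssim1$, which is false for large $n$. ∎
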